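\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Ree}{\mathbb{R}}
\newcommand{\Tee}{\mathbb{T}}
\newcommand{\Zee}{\mathbb{Z}}
\newcommand{\fH}{\mathcal{H}}
\newcommand{\fJ}{\mathcal{J}}
\newcommand{\fP}{\mathcal{P}}
\newcommand{\ffl}{\mathfrak{l}}
\newcommand{\fal}{\mathrm{A}}
\newcommand{\fsal}{\mathrm{B}}
\newcommand{\bl}{\mathrm{L}}
\newcommand{\wstar}{\mathrm{W}^*}
\newcommand{\coh}{\check{\mathrm{H}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Invertible elements of $\fsal(G)$]{On invertible elements of Fourier-Stieltjes algebras}
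\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend J.\ L.\ Taylor's theorems on the cohomology of measure algebras to the Fourier-Stieltjes algebra $\fsal(G)$ of an arbitrary locally compact group $G$. The \v{C}ech cohomology of the spectrum of $\fsal(G)$ is a direct sum over critical idempotents, each of which comes from a locally compact completion of an open subgroup. It follows that every invertible element of $\fsal(G)$ is an exponential times a finite product of explicit functions, built from homomorphisms of open subgroups into $\Tee$ and $\Ree$.
\end{abstract}

\subjclass{Primary 43A30; Secondary 43A10, 46J20, 22D25}

\maketitle

\subsection{History and context}
For a locally compact abelian group $G$, the Fourier-Stieltjes algebra $\fsal(G)$ is the measure algebra of $\widehat{G}$. Its Gelfand spectrum is notoriously complicated, yet the cohomology of this spectrum can be computed. The two lowest degrees have concrete meanings: $\coh^0$ is the group of integer-valued elements, and $\coh^1$ is the group of invertible elements modulo exponentials. Degree zero is understood for all groups.

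\begin{theorem}\label{theo:host}
{\rm (Cohen \cite{cohen} for abelian $G$; Host \cite{host})}
The integer-valued elements of $\fsal(G)$ are the integer combinations of indicator functions of cosets of open subgroups.
\end{theorem}

To describe the higher degrees we recall the {\it spine} of $\fsal(G)$, defined for general $G$ by Ilie and Spronk \cite{ilies}. It is the closed span of the algebras $\fal(L)\circ\theta$, where $\theta:G\to L$ is a continuous homomorphism into a locally compact group and $\fal(L)$ is the Fourier algebra.

\begin{theorem}\label{theo:taylor}
{\rm (Taylor \cite{taylor,taylorB})}
Let $G$ be abelian.
\begin{itemize}
\item[(i)] The cohomology of the spectrum of $\fsal(G)$ is $\bigoplus_\tau\coh^*_c(G_\tau)$, where $\tau$ runs over the locally compact group topologies on $\widehat{G}$ refining the given one, and $G_\tau$ is the dual of $(\widehat{G},\tau)$.
\item[(ii)] Each invertible element of $\fsal(G)$ is of the form $v\exp w$, with $v$ in the spine and $w$ in $\fsal(G)$.
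\end{itemize}
\end{theorem}

The non-abelian theory was begun by Walter \cite{walter}, who studied the spectrum of $\fsal(G)$ as a semigroup of operators, together with its critical elements. The natural question is whether, for non-abelian $G$,
\[
\mbox{\it each invertible element is a spine element times an exponential.}\tag{$\dagger$}
\]
Thamizhazhagan \cite{tham} proved this for many totally minimal groups and for the $ax+b$ group. As far as we know, the invertible elements have not been described in general, even for connected groups, and neither has the higher cohomology.

We solve both problems for every locally compact group. It turns out that ($\dagger$) holds for all connected groups, fails for free groups and for $\Zee\wr\Zee/2$, and becomes true in general once homomorphisms of open subgroups are admitted.

Our approach has a parallel in the method of Spronk \cite{spronkO,spronk}. There, central idempotents of the Eberlein compactification are matched with group topologies on $G$. Each splits a subalgebra off $\fsal(G)$, and the splittings are assembled into a grading over the ordered set of idempotents. We use all idempotents of the spectrum, central or not. They need not commute, but we shall see that the cohomology is still graded by them, and that those which contribute are again described by topologies.

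\subsection{Structure of this paper}
Section \ref{sec:crit} leads to Theorem \ref{theo:crit}, a non-abelian form of Taylor's critical point theorem. Section \ref{sec:coh} contains the computation of the cohomology, Theorem \ref{theo:coh}, and the description of invertible elements, Theorem \ref{theo:inv}. The notion of criticality, and the use of the powers $h^t$ as homotopies, are Taylor's. Theorems \ref{theo:host} and \ref{theo:taylor} are not used in the proofs.

\subsection{Background and notation}
We regard $\fsal(G)$ as the predual of $\wstar(G)$. This algebra acts on the space $\fH$ of the universal representation, so every normal state is a vector state, and we view $G$ as a subset of it. Let $\Gamma$ be the normal $*$-homomorphism with $\Gamma(s)=s\otimes s$ for $s$ in $G$. The spectrum of $\fsal(G)$ is
\[
S=\{x\in\wstar(G)\setminus\{0\}:\Gamma(x)=x\otimes x\},
\]
a weak* compact $*$-semigroup of contractions with separately continuous product \cite{walter}. We treat elements of $\fsal(G)$ as functions on $S$; they are determined by their values on $G$. For $x,y$ in $S$, the map $u\mapsto u(x\,\cdot\,y)$ is a contractive unital endomorphism of $\fsal(G)$.

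If $h\in S$ is positive, then $t\mapsto h^t$ is a strongly continuous path in $S$ on $[0,\infty]$. Here $h^0$ is the support of $h$ and $h^\infty$ is the projection onto its fixed vectors.

We use the following standard results.
\begin{itemize}
\item[(a)] (Eymard \cite{eymard}) Composition with a continuous homomorphism is contractive on Fourier-Stieltjes algebras, and extension by zero from an open subgroup is isometric. Extension by zero, restriction to an open subgroup, and composition with a quotient map with compact kernel all preserve Fourier algebras. The algebra $\fal(L)$ is regular with spectrum $L$, and its compactly supported elements are dense.
\item[(b)] (\cite{mz}) A locally compact group has an open almost connected subgroup, and this has arbitrarily small compact normal subgroups with Lie quotient. A connected Lie group $L$ has a compact connected subgroup $M$ with $L/M\cong\Ree^d$ and $L\cong\Ree^d\times M$ as spaces.
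\item[(c)] (Nelson \cite{nelson}) Analytic vectors are dense in every continuous representation of a Lie group on a Banach space.
\item[(d)] (\v{S}ilov, Arens and Royden; see \cite{gamelin}) A commutative unital Banach algebra $B$ contains an idempotent for each clopen subset of its spectrum $\Sigma$. The Gelfand transform identifies $B^{-1}/\exp B$ with $\coh^1(\Sigma)$, the group of homotopy classes of maps $\Sigma\to\Tee$.
\item[(e)] (\cite{es}) \v{C}ech cohomology $\coh^*$ of compact spaces, always with integer coefficients, takes inverse limits to direct limits and has Mayer-Vietoris sequences for closed covers. For $Y$ open in a compact space $X$ we have $\coh^*(X,X\setminus Y)=\coh^*_c(Y)$.
\end{itemize}

\section{Critical idempotents and topologies}\label{sec:crit}

Idempotents of $S$ are contractions, hence projections. An idempotent $p$ is {\it critical} if it is isolated in $\{h\in S:0\leq h\leq p\}$. We put $S_p=pSp$ and
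\begin{gather*}
H_p=\{x\in S:x^*x=xx^*=p\},\qquad Y_p=\{x\in S:x^*x=p\},\\
G_p=\{s\in G:sp=ps\},\qquad \theta_p:G_p\to H_p,\quad\theta_p(s)=sp.
\end{gather*}
A contraction whose compression to a subspace is unitary is reduced by that subspace. Thus for $x$ in $S$,
\begin{equation}\label{eq:reduce}
pxp\in H_p\quad\text{implies}\quad xp=px=pxp.
\end{equation}
An average of finitely many normal states is a vector state. It follows that the sets
\begin{equation}\label{eq:base}
\{x\in S_p:\|x\eta-\eta\|<\eps\},\qquad \eta\in p\fH,\ \|\eta\|=1,\ \eps>0,
\end{equation}
form a neighbourhood base at $p$ in $S_p$.

\begin{lemma}\label{lem:open}
If $p$ is critical, then $H_p$ is open in $S_p$ and in $Sp$, and $Y_p$ is open in $Sp$. Moreover $H_p$ is a locally compact group, and $G_p=\{s\in G:psp\in H_p\}$ is an open subgroup of $G$.
\end{lemma}

\begin{proof}
By \eqref{eq:base} there are $\eps>0$ and a unit vector $\eta$ in $p\fH$ such that $p$ is the only $h$ in $S$ with $0\leq h\leq p$ and $\langle h\eta,\eta\rangle>1-\eps$. Hence $Y_p=\{x\in Sp:\|x\eta\|^2>1-\eps\}$, which is open by weak lower semicontinuity of the norm. Likewise $H_p$ is the open set of $x$ in $S_p$ for which both $\|x\eta\|^2$ and $\|x^*\eta\|^2$ exceed $1-\eps$. It is a group of unitaries on $p\fH$, hence a topological group. The remaining claims follow from \eqref{eq:reduce}.
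\end{proof}

We fix a critical $p$ and write $H=H_p$. The algebra
\[
\fsal_p=\{u(p\,\cdot\,p):u\in\fsal(G)\}
\]
is a closed unital subalgebra of $\fsal(G)$ with spectrum $S_p$. Translations by $H$ act on it norm continuously, by isometric automorphisms. We aim to show that $\fsal_p$ contains $\fal(H)$, extended by zero. At this stage it is not even clear that $\fsal_p$ has a non-zero element vanishing off $H$.

We first pass to a Lie group. Let $H'$ be an open almost connected subgroup of $H$, and let $V\subseteq H'$ be a compact neighbourhood of $p$. Choose a set \eqref{eq:base} inside $V$, with $\eps<1$. Then choose a compact normal subgroup $K$ of $H'$, with Lie quotient, which moves $\eta$ by less than $\eps/4$. Put $e_K=\int_Kk\,dk$ and $\fH_K=e_K\fH$.

Any vector within $\eps/2$ of $\eta$ has its stabilizer in $S_p$ contained in $V$. This applies to $e_K\eta$. So the kernel of the action of $H'$ on $\fH_K$ is a compact subgroup of $V$. We replace $K$ by this kernel, which does not change $\fH_K$. Now $K\subseteq V$, the Lie group $L=H'/K$ acts faithfully on $\fH_K$, and by (c) some analytic vector in $\fH_K$ has its stabilizer in $V$.

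Let $\ffl$ be the Lie algebra of $L$ and $n=\dim L$. Put
\[
\fsal_p^K=\{u\in\fsal_p:u(k\,\cdot)=u\text{ for all }k\text{ in }K\}.
\]
Elements of this algebra restrict on $H'$ to functions on $L$. Each $y$ in $L$ gives an automorphism $T_yu=u(y\,\cdot)$ of it. Let $\fsal^\omega$ be the set of $u$ in $\fsal_p^K$ for which $X\mapsto T_{\exp X}u$ is real analytic near $0$ in $\ffl$. We denote the holomorphic extension of this map to a ball of $\ffl_{\mathbb C}$ by $Z\mapsto u^Z$. The set $\fsal^\omega$ is a unital subalgebra, and it contains the inverse of any of its elements which has no zero on $S_p$.

For $n$-tuples we write $g\cdot f=\sum_jg_jf_j$.

\begin{lemma}\label{lem:phase}
Suppose that $n\geq1$. There are an identification $\ffl=\Ree^n$ and tuples $f,g$ in $(\fsal^\omega)^n$, both vanishing on $K$, such that
\begin{itemize}
\item[(i)] $f(\exp X)=X+O(|X|^2)$ on $L$; and
\item[(ii)] on $S_p\setminus K$ we have $f_1\neq0$ and $\re(g\cdot f)>|\im f|$.
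\end{itemize}
\end{lemma}

\begin{proof}
Let $\fP\subseteq\fsal^\omega$ be the convex hull of the vector states of unit analytic vectors in $\fH_K$. For $v$ in $\fP$ we have $|v|\leq 1$ on $S_p$. The set $Z(v)=\{x\in S_p:v(x)=1\}$ is the common stabilizer of the vectors defining $v$. So it contains $K$, and $Z$ takes proper convex combinations to intersections. Some $Z(v)$ is a compact subgroup of $H'$. Closed subgroups of a compact Lie group satisfy the descending chain condition, and $L$ acts faithfully. Hence there is $v_0$ in $\fP$ with $Z(v_0)=K$.

For $v$ in $\fP$ define the real linear form $m_v$ on $\ffl$ by
\[
v(\exp X)=1+im_v(X)+O(|X|^2).
\]
We claim that $0$ is an interior point of the convex set $\{m_v:v\in\fP\}$. If not, there is $X\neq0$ with $m_v(X)\geq0$ for all $v$. Let $\exp tX$ act on $\fH_K$ as $e^{itD}$. The analytic vectors form a core for $D$, so $D\geq0$.

For $u$ in $\fsal_p^K$, the function $z\mapsto\langle u,e^{izD}e_K\rangle$ is continuous on $\im z\geq0$ and holomorphic in the interior. For real $z$ it equals $u(\exp zX)$. By uniqueness of holomorphic continuation, $u\mapsto\langle u,e^{-tD}e_K\rangle$ is a character of $\fsal_p^K$ for each $t>0$.

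Every character of $\fsal_p^K$ extends to $\fsal_p$. Indeed, its kernel generates a proper ideal of $\fsal_p$, since a relation $\sum_ja_ju_j=1$ with $u_j$ in the kernel could be averaged over $K$. We thus obtain $x_t$ in $S_p$ with $e_Kx_t=e^{-tD}e_K$. As $t\to0$ we have $v_0(x_t)\to1$, so by compactness $x_t\in H'$ for small $t$. Then $e^{-tD}$ is unitary, so $D=0$. This contradicts faithfulness, and the claim is proved.

Choose $v_1,\dots,v_n$ in $\fP$ for which the forms $m_{v_j}$ are a basis of $\ffl^*$. Mixing $v_1$ with a small multiple of $v_0$, we may suppose that $Z(v_1)=K$. Use these forms as coordinates on $\ffl$. By the claim there is $v$ in $\fP$ with $m_v=0$ which is a convex combination giving positive weight to each $v_j$. Put
\[
f_j=i(1-v_j),\qquad q=1-v.
\]
Then (i) holds. There is $c>0$ such that on $S_p$
\begin{equation}\label{eq:pos}
\im f_j=\re(1-v_j)\geq\tfrac12|f_j|^2,\qquad \re q\geq c\sum_j\im f_j,
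\end{equation}
and $\im f_1>0$ off $K$.

Since $m_v=0$, we have $q(\exp X)=\sum_{j,k}c_{jk}X_jX_k+O(|X|^3)$ for some scalars $c_{jk}$. Let $P=\sum_{j,k}c_{jk}f_jf_k$. By \eqref{eq:pos}, and because $H'$ is open in $S_p$, the ratio $(q-P)/\re q$ tends to $0$ as we approach $K$ in $S_p\setminus K$. For $\tau>0$ let
\[
Q=P+\frac{q-P}{f_1+i\tau}\,f_1=q-(q-P)\frac{i\tau}{f_1+i\tau}.
\]
The last fraction has modulus at most $1$. As $\tau\to0$ it tends to $0$ uniformly outside each neighbourhood of $K$. So for small $\tau$ we have $|Q-q|\leq\frac12\re q$ throughout $S_p$.

The first formula for $Q$ writes it as $g'\cdot f$, with $g'$ in $(\fsal^\omega)^n$ vanishing on $K$. By \eqref{eq:pos}, $g=(3/c)g'$ satisfies (ii).
\end{proof}

We now insert $f$ and $g$ into the Cauchy-Fantappi\`e type representation of the Dirac mass which is familiar in analytic microlocal analysis; compare \cite[\S9.6]{hormander}. Let $\Delta$ be the modular function of $L$.

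\begin{lemma}\label{lem:delta}
Suppose that $n\geq1$, and let $\gamma$ be an analytic vector for the left regular representation $\lambda$ on $\bl^1(L)$. Then some element of $\fsal_p^K$ vanishes on $S_p\setminus H'$ and is given on $L$ by $y\mapsto\Delta(y)^{-1}\gamma(y^{-1})$.
\end{lemma}

\begin{proof}
Normalize left Haar measure to have density $1$ at the origin in exponential coordinates. For $\xi$ in $\Ree^n\setminus\{0\}$, with $\zeta=\xi/|\xi|$, put
\[
\phi_\zeta=i\zeta\cdot f-g\cdot f,\qquad w_\xi=(1+i\zeta\cdot g)\exp(|\xi|\phi_\zeta).
\]
By Lemma \ref{lem:phase}, $\re\phi_\zeta\leq0$ on $S_p$. Outside any neighbourhood of $K$ it is bounded above by a negative constant, uniformly in $\zeta$. Write $\gamma\star u=\int_L\gamma(y)T_yu\,dy$, so that $\|\gamma\star u\|\leq\|\gamma\|_1\|u\|$. We show that the required element is
\begin{equation}\label{eq:int}
u=(2\pi)^{-n}\int_{\Ree^n}\gamma\star w_\xi\,d\xi.
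\end{equation}

{\it Convergence.} Let $\partial_\zeta$ be the derivative at $t=0$ of $T_{\exp t\zeta}$. In norm, and uniformly in $\zeta$,
\[
\phi_\zeta^{i\eps\zeta}=\phi_\zeta+i\eps\,\partial_\zeta\phi_\zeta+O(\eps^2).
\]
On $K$ we have $\partial_\zeta\phi_\zeta=i$. So $\re(i\partial_\zeta\phi_\zeta)\leq-1/2$ on a neighbourhood of $K$ independent of $\zeta$. Outside this neighbourhood $\re\phi_\zeta$ is uniformly negative. Hence for a sufficiently small fixed $\eps>0$,
\[
\re\phi_\zeta^{i\eps\zeta}\leq-\eps/4\quad\text{on }S_p,\text{ for every }\zeta.
\]
The elements $\phi_\zeta^{i\eps\zeta}$ form a norm compact set. Cauchy's formula, with a contour common to all of them, gives
\[
\bigl\|\exp(|\xi|\phi_\zeta^{i\eps\zeta})\bigr\|\leq Ce^{-\eps|\xi|/8}.
\]

For real $z$, left invariance of Haar measure gives
\[
\gamma\star w_\xi=\bigl(\lambda(\exp(-z\zeta))\gamma\bigr)\star\Bigl((1+i\zeta\cdot g^{z\zeta})\exp(|\xi|\phi_\zeta^{z\zeta})\Bigr).
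\]
Both factors on the right extend holomorphically to a disc in $z$ which does not depend on $\xi$, and the identity persists there. We may suppose that this disc contains $i\eps$. Taking $z=i\eps$ yields $\|\gamma\star w_\xi\|\leq C'e^{-\eps|\xi|/8}$. Thus \eqref{eq:int} converges in $\fsal_p^K$.

{\it Values off $H'$.} We claim that
\begin{equation}\label{eq:zero}
\int_{\Ree^n}w_\xi(x)\,d\xi=0\qquad\text{for }x\in S_p\setminus K.
\end{equation}
Indeed, put $\kappa(\xi)=\xi+i|\xi|g(x)$, whose Jacobian is $1+i\zeta\cdot g(x)$. Then $w_\xi(x)\,d\xi$ is the exterior derivative of
\[
(if_1(x))^{-1}e^{i\kappa\cdot f(x)}\,d\kappa_2\wedge\dots\wedge d\kappa_n.
\]
This form decays exponentially. Apply Stokes' theorem on annuli. The inner boundary term tends to $0$, by boundedness of the form if $n\geq2$ and by its continuity if $n=1$. This gives \eqref{eq:zero}.

If $x\notin H'$, then $H'x$ lies in the compact set $S_p\setminus H'$, where $w_\xi$ decays exponentially and uniformly. Fubini's theorem and \eqref{eq:zero} give $u(x)=0$.

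{\it Values on $L$.} For a smooth integrable function $\psi$ on $L$ we show that
\begin{equation}\label{eq:dirac}
\int_{\Ree^n}\int_L\psi(y)w_\xi(y)\,dy\,d\xi=(2\pi)^n\psi(e).
\end{equation}
Take $\chi$ in $C_c^\infty(\Ree^n)$ equal to $1$ near $0$, and work in exponential coordinates, where Haar measure has density $j$. By Fubini's theorem and \eqref{eq:zero}, we may multiply $\psi$ by $\chi(\cdot/r)$, for any small $r>0$, without changing the left side. After rescaling $X$ and $\xi$, the left side becomes
\[
\int_{\Ree^n}\int_{\Ree^n}\chi(X)(\psi j)(rX)\bigl(1+i\zeta\cdot g(rX)\bigr)
\exp\bigl(|\xi|r^{-1}\phi_\zeta(rX)\bigr)\,dX\,d\xi.
\]
As $r\to0$, the amplitude tends to $\psi(e)\chi(X)$ and $r^{-1}\phi_\zeta(rX)$ tends to $i\zeta\cdot X$. Both limits hold with all derivatives on the support of $\chi$, uniformly in $\zeta$. Since $\re\phi_\zeta\leq0$, integrating by parts $n+1$ times in the direction $\zeta$ bounds the inner integral by $C(1+|\xi|)^{-n-1}$, uniformly for small $r$. Dominated convergence and Fourier inversion give \eqref{eq:dirac}.

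All distributional derivatives of $\gamma$ are locally integrable, so $\gamma$ is smooth. For $x$ in $L$ we have
\[
(\gamma\star w_\xi)(x)=\Delta(x)^{-1}\int_L\gamma(yx^{-1})w_\xi(y)\,dy,
\]
and \eqref{eq:dirac} gives $u(x)=\Delta(x)^{-1}\gamma(x^{-1})$.
\end{proof}

We can now prove the critical point theorem.

\begin{theorem}\label{theo:crit}
Let $G$ be a locally compact group and $p$ a critical idempotent of $S$.
\begin{itemize}
\item[(i)] For each $a$ in $\fal(H_p)$ there is $\tilde a$ in $\fsal(G)$ such that, for all $x$ in $S$,
\[
\tilde a(x)=\begin{cases}a(pxp)&\text{if }pxp\in H_p,\\0&\text{otherwise.}\end{cases}
\]
\item[(ii)] The homomorphism $\theta_p:G_p\to H_p$ has dense range.
\item[(iii)] $Y_p$ is the disjoint union of the open sets $sH_p$, where $sG_p$ runs over $G/G_p$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Suppose that $u$ in $\fsal_p$ vanishes on $S_p\setminus H$. As a function on $G$ it is $u|_H\circ\theta_p$, extended by zero. So (a) gives
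\begin{equation}\label{eq:norm}
\|u\|_{\fsal(G)}\leq\|u|_H\|_{\fsal(H)}.
\end{equation}
Let $\fJ$ be the space of functions on $L$ which come from elements of $\fsal_p^K$ vanishing off $H'$. By \eqref{eq:norm}, $\fJ$ is closed in $\fsal(L)$. It is invariant under right translations.

We check that $\fal(L)\subseteq\fJ$. If $n=0$, then $K$ is clopen in $S_p$, and the inclusion follows from (d). If $n\geq1$, then Lemma \ref{lem:delta} and (c) show that $\fJ\cap\bl^1(L)$ is dense in $\bl^1(L)$. Let $a$ in $\fal(L)$ have compact support, and let $\beta\in\fJ\cap\bl^1(L)$. Then $\beta*a$ is an integral of right translates of $\beta$, so it lies in $\fJ$. The map $\beta\mapsto\beta*a$ is continuous from $\bl^1(L)$ to $\fal(L)$, and $a$ is in the closure of its range. Hence $a\in\fJ$, and the inclusion follows.

By \eqref{eq:norm}, the set of $a$ in $\fal(H)$ for which $\tilde a$ exists is a closed, translation invariant subspace. We have shown that it contains $\fal(H'/K)$ for arbitrarily small $K$. The translates of these spaces span a dense subspace of $\fal(H)$.

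(ii) Otherwise some non-zero $a$ in $\fal(H)$ vanishes on $\theta_p(G_p)$. Then $\tilde a$ vanishes on $G$ but not on $S$, which is impossible.

(iii) Let $x\in Y_p$, and take $a$ in $\fal(H)$ with $a(p)\neq0$. The element $\tilde a(x^*\,\cdot)$ of $\fsal(G)$ is non-zero at $x$, hence at some $s$ in $G$. So $y=x^*sp$ lies in $H$. Then the partial isometry $x^*$ is isometric on the range of $sp$, so $sp=xx^*sp=xy$. Thus $x\in sH$. The rest follows from Lemma \ref{lem:open}.
\end{proof}

It remains to list the critical idempotents in terms of $G$. Let $\theta$ be a continuous homomorphism from an open subgroup of $G$ into a locally compact group. A {\it window} of $\theta$ is a set $\theta^{-1}(V)$, where $V$ is a relatively compact open neighbourhood of the identity. Two windows are {\it commensurable} if each is covered by finitely many left translates of the other. By Theorem \ref{theo:crit} (ii), all windows of $\theta_p$ are commensurable.

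\begin{proposition}\label{prop:windows}
Assigning to $p$ the class of the windows of $\theta_p$ gives a bijection from the critical idempotents onto the commensurability classes of windows in $G$.
\end{proposition}

\begin{proof}
Suppose that the windows of $\theta_p$ are covered by finitely many translates of a window of $\theta_{p'}$. Choose $a$ in $\fal(H_p)$ with compact support and $a(p)=1$, and $b$ in $\fal(H_{p'})$ equal to $1$ on a neighbourhood of $p'$. Then for suitable $s_1,\dots,s_r$ in $G$,
\[
\tilde a\prod_j\bigl(1-\tilde b(s_j^{-1}\,\cdot)\bigr)=0
\]
on $G$, and hence on $S$. Evaluating at $p$ shows that $s_j^{-1}pp'\in H_{p'}$ for some $j$. So $p'pp'=p'$, that is, $p'\leq p$. Injectivity follows.

Now let $\theta:U\to L$ be any homomorphism as above. Induce from $U$ to $G$ the composition of $\theta$ with the regular representation $\lambda$ on $\bl^2(L)$. The coefficients of the induced representation on the subspace $\bl^2(L)$ are the functions $a\circ\theta$, $a\in\fal(L)$, extended by zero. Each $x$ in $S$ thus gives either the zero functional or a character of $\fal(L)$. Accordingly, its compression to $\bl^2(L)$ is either $0$ or $\lambda(\rho(x))$, for some $\rho(x)$ in $L$.

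The set $O$ where the second case occurs is an open $*$-subsemigroup of $S$, and $\rho:O\to L$ is a continuous proper homomorphism. We have $O\cap G=U$ and $\rho|_U=\theta$. Every positive element of $O$ lies in the compact $*$-semigroup $T=\rho^{-1}(e)$.

The projections in $T$ are closed under meets, since $p_1\wedge p_2=(p_1p_2p_1)^\infty$. So there is a least one, $p$. If $h\in O$ and $0\leq h\leq p$, then $p\leq h^\infty\leq h$, so $h=p$. Hence $p$ is critical, and $O\cap S_p$ is an open subgroup of $H_p$ on which $\rho$ is proper. Finally, $s\in U$ if and only if $psp\in O$, and then $\theta(s)=\rho(\theta_p(s))$. So each window of $\theta$ is a window of $\theta_p$.
\end{proof}

\section{Cohomology and invertible elements}\label{sec:coh}

For critical $p$, define a map of $S$ into the one-point compactification of $Y_p$ by
\[
r_p(x)=xp\ \text{ if }xp\in Y_p,\qquad r_p(x)=\infty\ \text{ otherwise}.
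\]
It is continuous, by Lemma \ref{lem:open}. Note that $xp\in Y_p$ exactly when $p\leq x^*x$. Pulling back gives homomorphisms $r_p^*:\coh^k_c(Y_p)\to\coh^k(S)$.

\begin{theorem}\label{theo:coh}
For every locally compact group $G$ and every $k\geq0$, the maps $r_p^*$ give an isomorphism
\[
\coh^k(S)\cong\bigoplus_{p\text{ critical}}\coh^k_c(Y_p)
\cong\bigoplus_{p\text{ critical}}\ \bigoplus_{G/G_p}\coh^k_c(H_p).
\]
\end{theorem}

\begin{proof}
The second isomorphism is Theorem \ref{theo:crit} (iii).

Call a closed set $I\subseteq S$ {\it hereditary} if it contains every $y$ in $S$ with $y^*y\leq x^*x$ for some $x$ in $I$. Such sets are stable under finite unions and arbitrary intersections. Examples are $Sp$ for any idempotent $p$, and $Z_p=Sp\setminus Y_p$ for critical $p$. For hereditary $I$ consider
\[
\Phi_I^k=\sum r_p^*:\bigoplus_{p\in I\text{ critical}}\coh^k_c(Y_p)\to\coh^k(I).
\]
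If $p\notin I$, then $r_p=\infty$ on $I$. So restriction to a smaller hereditary set corresponds to discarding summands.

We prove by induction on $k$ that all the maps $\Phi_I^k$ are bijective, the case $k=-1$ being trivial. The classes in the range of $\Phi_I^{k-1}$ are defined on all of $S$. So the inductive hypothesis gives:
\begin{equation}\label{eq:onto}
\coh^{k-1}(S)\to\coh^{k-1}(I)\text{ is onto for every hereditary }I.
\end{equation}

{\it Injectivity.} Suppose that $\sum r_p^*c_p=0$ on $I$, and that $p$ is minimal among the finitely many indices with $c_p\neq0$. Restricting to $Sp$ gives $r_p^*c_p=0$ in $\coh^k(Sp)$. In the exact sequence
\begin{equation}\label{eq:les}
\coh^{k-1}(Sp)\to\coh^{k-1}(Z_p)\to\coh^k_c(Y_p)\to\coh^k(Sp)\to\coh^k(Z_p)
\end{equation}
the first map is onto, by \eqref{eq:onto}. Hence $c_p=0$, a contradiction.

{\it Surjectivity.} Suppose that $c\in\coh^k(I)$ is not in the range of $\Phi_I^k$. Call a hereditary $J\subseteq I$ {\it bad} if $c|_J$ is not in the range of $\Phi_J^k$. A class which vanishes on the intersection of a chain of compact sets vanishes on a member of the chain. So the intersection of a chain of bad sets is bad. By Zorn's lemma we may suppose that $I$ has no proper bad subset. Clearly $I\neq\varnothing$.

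The set $I$ is not a union of two proper hereditary subsets $I_1,I_2$. If it were, we could write $c|_{I_j}=\Phi^k_{I_j}(a_j)$. By injectivity, $a_1$ and $a_2$ have the same components at each $p$ in $I_1\cap I_2$, so they combine to give an element $a$. Then $c-\Phi_I^k(a)$ vanishes on $I_1$ and on $I_2$. By \eqref{eq:onto}, the Mayer-Vietoris map $\coh^{k-1}(I_1\cap I_2)\to\coh^k(I)$ is zero. So $c=\Phi^k_I(a)$, a contradiction.

For a normal state $\omega$ put $M_\omega=\sup_{x\in I}\omega(x^*x)$. For $\eps>0$ the set
\[
\{x\in I:\omega(x^*x)\leq M_\omega-\eps\}
\]
is a proper hereditary subset of $I$, and finitely many such sets cannot cover $I$. So there is a net $(x_\alpha)$ in $I$ with $\omega(x_\alpha^*x_\alpha)\to M_\omega$ for every $\omega$. Then $x_\alpha^*x_\alpha$ tends weak* to a positive $h$ in $S$, and $x^*x\leq h$ for all $x$ in $I$. Since $h-x_\alpha^*x_\alpha\geq0$, the convergence is strong. Hence $|x_\alpha|\to h^{1/2}$ strongly, and $h^{1/2}\in I$. We conclude that
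\[
I=\{x\in S:x^*x\leq h\}.
\]

If $h$ is a critical idempotent $p$, then $I=Sp$. By minimality, $c|_{Z_p}$ is in the range of $\Phi^k_{Z_p}$. Exactness of \eqref{eq:les} then puts $c$ in the range of $\Phi_I^k$, a contradiction.

In the remaining cases we find an idempotent $p_0$ with
\begin{equation}\label{eq:retract}
Sp_0\subsetneq I\qquad\text{and}\qquad c=R_{p_0}^*(c|_{Sp_0}),
\end{equation}
where $R_y(x)=xy$.

If $h$ is not idempotent, take $p_0=h^\infty$. The maps $R_{h^t}$, $0\leq t\leq\infty$, form a homotopy in $I$ from the identity to $R_{p_0}$. This gives \eqref{eq:retract}.

If $h$ is a non-critical idempotent, take $h_\beta\neq h$ in $S$ with $0\leq h_\beta\leq h$ and $h_\beta\to h$. Again the convergence is strong, so $R_{h_\beta}$ tends uniformly to the identity of $I$. The class $c$ is pulled back from a finite polyhedron, and uniformly close maps into a polyhedron are homotopic. So $R_{h_\beta}^*c=c$ for some $\beta$. The maps $R_{h_\beta^t}$, $1\leq t\leq\infty$, now give \eqref{eq:retract} with $p_0=h_\beta^\infty$.

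By minimality, $c|_{Sp_0}=\sum_{p\leq p_0}r_p^*c_p$. Since $r_p\circ R_{p_0}=r_p$ for $p\leq p_0$, we get from \eqref{eq:retract} that $c=\sum_{p\leq p_0}r_p^*c_p$ on $I$. This final contradiction completes the induction.
\end{proof}

Let $\mathrm{c}(r)=(r-i)/(r+i)$ be the Cayley transform, so that $\mathrm{c}-1\in\fal(\Ree)$. We call a function $u$ on $G$ {\it elementary} if there are an open subgroup $U$ and $s$ in $G$ such that $u=1$ off $sU$, and either
\[
u(st)=\chi(t)\quad(t\in U)\qquad\text{or}\qquad u(st)=\mathrm{c}(\varphi(t))\quad(t\in U).
\]
Here $\chi:U\to\Tee$ and $\varphi:U\to\Ree$ are continuous homomorphisms. By (a), such a function belongs to $\fsal(G)$. Its inverse is its complex conjugate, which is also elementary.

\begin{theorem}\label{theo:inv}
Let $G$ be any locally compact group. An element $u$ of $\fsal(G)$ is invertible if and only if
\[
u=u_1\cdots u_r\exp w
\]
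with $u_1,\dots,u_r$ elementary and $w$ in $\fsal(G)$.
\end{theorem}

\begin{proof}
Such products are invertible. For the converse, by (d) and Theorem \ref{theo:coh}, it suffices to show that each group $r_p^*\coh^1_c(Y_p)$ is generated by classes of elementary functions.

First let $L$ be a connected Lie group, with $M$ and $d$ as in (b). Then $\coh^1_c(L)\cong\coh^{1-d}(M)$, which vanishes if $d\geq2$. If $d=0$, then $L$ is compact and each class is represented by a character. If $d=1$, then the compact connected group $M$ acts trivially on the line $L/M$, so it is normal. The quotient map is then a proper homomorphism $\varphi:L\to\Ree$, and $\mathrm{c}\circ\varphi$ generates $\coh^1_c(L)\cong\Zee$. In every case, $\coh^1_c(L)$ is generated by functions $F$ of the form $\chi$ or $\mathrm{c}\circ\varphi$ with $F-1\in\fal(L)$.

Now $Y_p$ is a disjoint union of left translates of an open almost connected subgroup $H'$ of $H_p$. By (b) and (e), $\coh^1_c(H')$ is the direct limit of the groups $\coh^1_c(H'/K)$, over the Lie quotients with compact kernel. Each such quotient is a disjoint union of translates of its identity component. Hence $\coh^1_c(Y_p)$ is generated by functions which equal $1$ off a set $xH''$ and are given on it by $xy\mapsto F(y)$. Here $x\in Y_p$, $H''$ is an open subgroup of $H_p$, and $F$ is of the form $\chi$ or $\mathrm{c}\circ\varphi$ on $H''$, with $F-1\in\fal(H'')$.

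By Theorem \ref{theo:crit} (ii) and (iii), the representative $x$ of each set $xH''$ may be chosen of the form $sp$, with $s$ in $G$. Let $a$ in $\fal(H_p)$ be $F-1$, extended by zero. By Theorem \ref{theo:crit} (i) and \eqref{eq:reduce}, the composition of our generator with $r_p$ is the Gelfand transform of $1+\tilde a(s^{-1}\,\cdot)$. On $G$ this is an elementary function, with $U=\theta_p^{-1}(H'')$.
\end{proof}

\begin{corollary}\label{cor:conn}
If $G$ is connected, then the invertible elements of $\fsal(G)$ are the functions
\[
\chi\,(\mathrm{c}\circ\varphi_1)\cdots(\mathrm{c}\circ\varphi_r)\exp w,
\]
where $\chi:G\to\Tee$ and $\varphi_j:G\to\Ree$ are continuous homomorphisms and $w\in\fsal(G)$. In particular, {\rm($\dagger$)} holds for $G$.
\end{corollary}

\begin{proof}
The only open subgroup is $G$. Translating $\chi$ multiplies it by a constant. Translating $\mathrm{c}\circ\varphi$ moves it along a norm continuous path of invertible elements, and so multiplies it by an exponential. The functions $\chi$ and $\mathrm{c}\circ\varphi$ lie in the spine, which is an algebra \cite{ilies}.
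\end{proof}

\begin{corollary}\label{cor:log}
Every invertible element of $\fsal(G)$ has a logarithm in $\fsal(G)$ if and only if every continuous character of every open subgroup of $G$ has finite range.
\end{corollary}

\begin{proof}
If the condition holds, then no open subgroup has a non-zero continuous homomorphism to $\Ree$. So each elementary function takes finitely many values on $G$, and hence on $S$. It therefore has a logarithm, and Theorem \ref{theo:inv} applies.

Conversely, let $\chi$ be a continuous character of an open subgroup $U$, and suppose that its extension by $1$ has a logarithm. Restrict to $U$ and apply the projection of $\fsal(U)$ onto its almost periodic part, which is a homomorphism (see \cite{spronkO}). We obtain $\chi=\exp w$, with $w$ continuous on the Bohr compactification of $U$. On the identity component of this compact group, $w-w(e)$ is a homomorphism into $i\Ree$, so it is zero. Thus $\chi$ factors through a profinite group and has finite range.
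\end{proof}

Our last example shows that the open subgroups in Theorem \ref{theo:inv} cannot be dispensed with.

\begin{example}
Let $G$ be a discrete group with conjugate elements $a,b$ of infinite order such that $\langle a\rangle\cap\langle b\rangle=\{e\}$. A non-abelian free group and $\Zee\wr\Zee/2$ are both of this kind. We show that ($\dagger$) fails for $G$.

Let $p_a$ and $p_b$ be the projections onto the closed spans of the eigenvectors of $a$ and of $b$. By the Jacobs-de Leeuw-Glicksberg theorem they lie in the weak* closure of $G$, hence in $S$.

Let $\theta:G\to L$ be a homomorphism into a locally compact group. The conjugate subgroups $\langle\theta(a)\rangle$ and $\langle\theta(b)\rangle$ are either both relatively compact or both infinite and discrete. Accordingly, $p_a$ and $p_b$ act on $\bl^2(L)$ both as the identity or both as zero. Hence $v(\cdot\,p_a)=v(\cdot\,p_b)$ for every $v$ in the spine.

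Let $u$ be a faithful character of $\langle a\rangle$, extended by $1$. Then $u-1$ is a difference of two vector states. Each of the two vectors is an eigenvector of $a$, and is orthogonal to its translates by non-zero powers of $b$. So $u(\cdot\,p_a)=u$ and $u(\cdot\,p_b)=1$. If $u=v\exp w$ with $v$ in the spine, then
\[
u=\frac{u(\cdot\,p_a)}{u(\cdot\,p_b)}=\exp\bigl(w(\cdot\,p_a)-w(\cdot\,p_b)\bigr).
\]
This is impossible, by the proof of Corollary \ref{cor:log}.
\end{example}

\end{document}
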